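\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\He}{\mathcal{H}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{intrthm}{Theorem}
\renewcommand{\theintrthm}{\Alph{intrthm}}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title{Gaussian chaos in arbitrary Banach spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
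A theorem of Latała gives the $L^p$ norm of a real Gaussian chaos of order $d$, up to constants depending only on $d$, in terms of norms indexed by partitions of $\{1,\ldots,d\}$. Adamczak, Latała and Meller conjectured a formula of the same kind for chaos with values in a Banach space. We prove their conjecture for every order and every Banach space. As a consequence, we obtain two-sided moment and tail estimates for all vector-valued polynomials of a Gaussian vector. The proof reduces the problem to an inequality of order one, which compares the norm of a Gaussian random operator with its entropy numbers.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $G_1,G_2,\ldots$ be independent standard Gaussian vectors in $H=\R^n$ and let $E$ be a Banach space. The moments of a linear function $A:H\to E$ of $G_1$ are determined by Gaussian concentration: for $p\geq 1$,
\begin{equation}\label{eq:orderone}
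\|A(G_1)\|_{L^p}\simeq \E\|A(G_1)\|+\sqrt p\sup_{|y|\leq 1}\|Ay\|.
\end{equation}
We are interested in multilinear functions. For a finite set $I\subset\N$, let $H_I$ be the Hilbertian tensor product of copies of $H$ indexed by $I$, and let $G_I=\bigotimes_{k\in I}G_k$. A decoupled Gaussian chaos of order $d$ is a random vector
\begin{equation}
A(G_{[d]})=\sum_{i_1,\ldots,i_d}a_{i_1,\ldots,i_d}\,G_1(i_1)\cdots G_d(i_d),
\end{equation}
where $[d]=\{1,\ldots,d\}$ and $A:H_{[d]}\to E$ is linear. Denote by $\Pi(I)$ the set of all families of pairwise disjoint nonempty subsets of $I$. A family need not cover $I$ and may be empty. For $A:H_I\to E$ and $\cP\in\Pi(I)$, put
\begin{equation}\label{eq:normdef}
\|A\|_{\cP}=\sup\Big\{\E\Big\|A\Big(\bigotimes_{J\in\cP}y_J\otimes G_{I\setminus\bigcup\cP}\Big)\Big\|:\ y_J\in H_J,\ |y_J|\leq 1\Big\}.
\end{equation}
Thus $\|A\|_\emptyset=\E\|A(G_I)\|$, and $\|A\|_{\{I\}}$ is the operator norm.

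For $E=\R$, Latała \cite{latala} proved that $\|A(G_{[d]})\|_{L^p}$ is equivalent to the sum of $p^{|\cP|/2}\|A\|_\cP$ over partitions $\cP$ of $[d]$. The upper bound for $d=2$ goes back to Hanson and Wright \cite{hw}, and other proofs for general $d$ are given in \cite{lehec} and \cite{adenali}. For arbitrary $E$, the classical estimate of Borell \cite{borell} and Arcones and Giné \cite{ag} reads
\begin{equation}\label{eq:borell}
\|A(G_{[d]})\|_{L^p}\simeq_d\sum_{J\subset[d]}p^{|J|/2}\,\E\sup_{|y_k|\leq 1}\Big\|A\Big(\bigotimes_{k\in J}y_k\otimes G_{[d]\setminus J}\Big)\Big\|.
\end{equation}
Here the suprema are inside the expectation, which makes the right-hand side hard to evaluate. Already for $E=\R$, estimating these terms is the main difficulty in Latała's theorem.

Adamczak, Latała and Meller conjectured, in \cite{alm1} for $d=2$ and in \cite{alm2} for all $d$, that the norms \eqref{eq:normdef} suffice in every Banach space. They proved the lower estimate. They also proved an upper estimate with additional terms, in which products of Gaussian variables are replaced by independent ones. For $d=2$ the additional term is $\E\|\sum a_{ij}g_{ij}\|$. This settles the conjecture for a class of spaces which includes $L^r$, $r<\infty$, with constants depending on the space. In general the additional terms are too large: if $A$ is the identity map into the $n\times n$ matrices with the trace norm, then $\E\|A(G_{[2]})\|\leq n$, whereas $\E\|\sum a_{ij}g_{ij}\|\simeq n^{3/2}$. For $d=2$ and arbitrary $E$, the conjecture was proved in \cite{alm1} up to factors logarithmic in $p$. These are the strongest earlier results known to us.

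Our main result (Theorem \ref{thm:main} below) is the conjecture in full.

\begin{intrthm}\label{intr:main}
For every Banach space $E$, every linear $A:H_{[d]}\to E$ and every $1\leq p<\infty$,
\begin{equation}
\|A(G_{[d]})\|_{L^p}\simeq_d\sum_{\cP\in\Pi([d])}p^{|\cP|/2}\|A\|_\cP .
\end{equation}
The constants depend only on $d$.
\end{intrthm}

Neither decoupling nor homogeneity is essential. The next statement (Theorem \ref{thm:poly}) extends a scalar result of Adamczak and Wolff \cite{aw}. The corresponding two-sided tail estimates are in Corollary \ref{cor:tails}.

\begin{intrthm}\label{intr:poly}
Let $f:H\to E$ be a polynomial of degree at most $d$, let $G$ be a standard Gaussian vector in $H$ and let $A_m=\E\nabla^mf(G)$. Then, for $1\leq p<\infty$,
\begin{equation}\label{eq:poly}
\|f(G)-\E f(G)\|_{L^p}\simeq_d\E\|f(G)-\E f(G)\|+\sum_{m=1}^d\ \sum_{\emptyset\neq\cP\in\Pi([m])}p^{|\cP|/2}\|A_m\|_\cP .
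\end{equation}
\end{intrthm}

The proof has two points of contact with the work of Rzeszut and Wojciechowski \cite{rw} on the Hoeffding decomposition. They write the projection of order $m$, up to a factor tending to $m^m/m!$, as an average of tensor products of first order projections acting on disjoint groups of variables. They also pass from order $m$ to order $m+1$ by combining a vector-valued inequality of order one with decoupling. Our induction on the order is in the spirit of this second device. The Gaussian counterpart of their identity is Lemma \ref{lem:split}, which in this setting is a form of classical decoupling \cite{kwapien}. It enters the entropy estimate, the inequality of order one and the passage to polynomials.

The main new ingredient is the inequality of order one, Theorem \ref{thm:core}. To prove it, we study the vector $x=x(G)$ at which a Gaussian random operator attains its norm, given noisy observations of both $G$ and $x$. If the theorem failed, the components of $x$ of orders zero and one would be small. A weak observation of $G$ would then reveal very little about $x$, and this forces the operator to have large entropy numbers. Conditioning on such observations is Eldan's stochastic localization \cite{eldan1}, in the form described in \cite{em}. The choice of an observation time at which the conditional covariance is small is borrowed from \cite{eldan2}.

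Section \ref{sec:prelim} collects the tools. In Section \ref{sec:entropy} we prove the lower estimate and a bound for entropy numbers. Section \ref{sec:core} contains the inequality of order one, and Section \ref{sec:chaos} the proofs of Theorems \ref{intr:main} and \ref{intr:poly}. The facts from filtering theory that we need are proved in Section \ref{sec:app}.

\section{Preliminaries}\label{sec:prelim}
\textbf{Gaussian vectors.} All spaces are real; a complex space is treated as a real one. The symbol $|\cdot|$ denotes a Euclidean norm, in particular the Hilbert--Schmidt norm of a matrix. Operator norms are denoted by $\|\cdot\|$. Constants implied by $\lesssim$ are absolute, and those implied by $\lesssim_d$ depend only on $d$.

We use the following standard facts, see \cite[Chapter 3]{lt}. If $G$ is a standard Gaussian vector, $F$ is a seminorm and $p\geq 1$, then
\begin{equation}\label{eq:conc}
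\|F(G)\|_{L^p}\lesssim\E F(G)+\sqrt p\sup_{|u|\leq1}F(u),\qquad \|F(G)\|_{L^2}\lesssim\E F(G).
\end{equation}
For any vectors $a_1,\ldots,a_N$,
\begin{equation}\label{eq:max}
\E\max_{j\leq N}\langle a_j,G\rangle\leq\sqrt{2\log N}\max_{j\leq N}|a_j|.
\end{equation}

\textbf{Tensor products.} We put $H_\emptyset=\R$ and $G_\emptyset=1$, and we identify $H_J\otimes H_{I\setminus J}$ with $H_I$. For $A:H_I\to E$, $J\subset I$ and $y\in H_J$, define $A_y:H_{I\setminus J}\to E$ by $A_yz=A(y\otimes z)$. Treating $M\in H_I$ as a functional, we obtain in the same way the contraction $M_y\in H_{I\setminus J}$. Since $G_J$ has identity covariance,
\begin{equation}\label{eq:contr}
\E|M_{G_J}|^2=|M|^2,\qquad \E\,(G_J\otimes M_{G_J})=M.
\end{equation}
Applying the second inequality of \eqref{eq:conc} to one variable at a time, together with Minkowski's integral inequality, gives
\begin{equation}\label{eq:kahane}
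\|A(G_I)\|_{L^2}\lesssim_d\E\|A(G_I)\|\qquad\text{for }|I|\leq d.
\end{equation}
We abbreviate
\begin{equation}
\Phi_p(A)=\max_{\cP\in\Pi(I)}p^{|\cP|/2}\|A\|_\cP .
\end{equation}
If $J\neq\emptyset$ and $y$ is in the unit ball of $H_J$, then $\|A_y\|_\cP\leq\|A\|_{\cP\cup\{J\}}$, so
\begin{equation}\label{eq:phimono}
\sqrt p\,\Phi_p(A_y)\leq\Phi_p(A).
\end{equation}

\textbf{Hoeffding decomposition and decoupling.} An integrable function $Q$ of independent variables indexed by $I$ decomposes as
\begin{equation}\label{eq:hoeff}
Q=\sum_{V\subset I}P_VQ,\qquad P_V=(\id-\E)^{\otimes V}\otimes\E^{\otimes I\setminus V},
\end{equation}
where the $k$-th factor acts on the $k$-th variable.

Let $\He_m:H\to H_{[m]}$ be the $m$-th Hermite tensor, that is, the polynomial satisfying $\E\He_m(G+u)=u^{\otimes m}$ for $u\in H$. For example, $\He_2(G)=G\otimes G-\E(G\otimes G)$. The Hermite expansion of a polynomial $f:H\to E$ is
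\begin{equation}\label{eq:hermite}
f=\sum_mf_m,\qquad f_m=\frac1{m!}A_m\circ\He_m,\qquad A_m=\E\nabla^mf(G).
\end{equation}

\begin{lem}\label{lem:split}
Let $G=m^{-1/2}(G_1+\ldots+G_m)$. Then
\begin{equation}\label{eq:split1}
\He_m(G)=m^{m/2}\,\E(G_{[m]}\mid G).
\end{equation}
If $f:H\to E$ is a polynomial of degree at most $m$, then
\begin{equation}\label{eq:split2}
(\id-\E)^{\otimes[m]}f(G)=m^{-m/2}A_m(G_{[m]}).
\end{equation}
Consequently, $f_m(G)=\frac{m^m}{m!}\,\E\big((\id-\E)^{\otimes[m]}f(G)\mid G\big)$.
\end{lem}
\begin{proof}
Under the density $\exp(\langle u,G\rangle-|u|^2/2)$, the vectors $G_k$ are independent with mean $u/\sqrt m$. Hence both sides of \eqref{eq:split1} have integral $u^{\otimes m}$ against this density. Such densities span a dense subspace of $L^2(\sigma(G))$, which proves \eqref{eq:split1}.

For \eqref{eq:split2}, expand $f(G)$ into monomials in the coordinates of $G_1,\ldots,G_m$. The operator annihilates each monomial which misses one of these vectors. The remaining monomials are linear in every $G_k$ and are left unchanged. They come from the leading term $A_m(G^{\otimes m})/m!$ of $f(G)$, and by the symmetry of $A_m$ their sum is $m^{-m/2}A_m(G_{[m]})$.
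\end{proof}

\begin{cor}\label{cor:dec}
Let $b:H_V\times H_V\to E$ be bilinear and let $G'_V$ be an independent copy of $G_V$. Then
\begin{equation}
\E\big\|(\id-\E)^{\otimes V}b(G_V,G_V)\big\|\leq2^{|V|}\,\E\|b(G_V,G'_V)\|.
\end{equation}
\end{cor}
\begin{proof}
Regard $b$ as a linear map on $\bigotimes_{k\in V}(H\otimes H)$. The random vector on the left is $b\big(\bigotimes_{k\in V}\He_2(G_k)\big)$. Write $G_k=(G_k'+G_k'')/\sqrt2$ with independent standard Gaussian summands. By \eqref{eq:split1} with $m=2$, used in each factor, this vector is the conditional expectation of $2^{|V|}b(G'_V,G''_V)$ given $(G_k)_{k\in V}$. Jensen's inequality finishes the proof.
\end{proof}

\textbf{Relative entropy.} We write $\Ent(\nu\mid\mu)=\int\log(\mathrm d\nu/\mathrm d\mu)\dd\nu$. Restricting both measures to the algebra generated by a set $S$ shows that
\begin{equation}\label{eq:entset}
\nu(S)\log\frac1{\mu(S)}\leq\Ent(\nu\mid\mu)+\log2.
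\end{equation}

\begin{thm}[Talagrand \cite{taltransp}]\label{thm:transport}
Let $\mu$ be a Gaussian measure on $H$ with covariance $v\cdot\id$, where $v>0$. For every probability measure $\nu$ with $\Ent(\nu\mid\mu)<\infty$ there is a coupling $(\xi,\xi')$ of $\nu$ and $\mu$ such that $\E|\xi-\xi'|^2\leq2v\Ent(\nu\mid\mu)$.
\end{thm}

If the measures depend measurably on a parameter, optimal couplings can be chosen measurably \cite[Corollary 5.22]{villani}. So the theorem applies to conditional distributions, possibly after enlarging the probability space.

\textbf{Observations in Gaussian noise.} For square integrable random vectors $\xi,\zeta$ in finite-dimensional Euclidean spaces, $\Cov(\xi,\zeta)$ is the matrix of covariances of their coordinates, and $\Cov(\xi)=\Cov(\xi,\xi)$. We have
\begin{equation}\label{eq:covcs}
|\Cov(\xi,\zeta)|^2\leq|\Cov(\xi)|\,|\Cov(\zeta)|.
\end{equation}
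Indeed, put $T_\xi h=\E\big(h(\xi-\E\xi)\big)$ for $h\in L^2$. Then $\Cov(\xi,\zeta)=T_\xi T_\zeta^*$, the left-hand side equals $\tr(T_\xi^*T_\xi T_\zeta^*T_\zeta)$, and $|T_\xi^*T_\xi|=|T_\xi T_\xi^*|$. So \eqref{eq:covcs} is the Cauchy--Schwarz inequality.

The next lemma is standard, see \cite{ls} and \cite{em}. A proof is included in Section \ref{sec:app}.

\begin{lem}\label{lem:filter}
Suppose that $\E|\xi|^2<\infty$ and that $|\zeta|$ has all exponential moments. Let $\mathcal G_0$ be a sigma algebra and let $Z$ be a standard Brownian motion independent of $(\xi,\zeta,\mathcal G_0)$. Put $Y_t=t\zeta+Z_t$ and $\mathcal G_t=\mathcal G_0\vee\sigma(Y_r:r\leq t)$. Denote by $\E_t$ and $\Cov_t$ the conditional expectation and covariance given $\mathcal G_t$, and by $\nu_t$ the conditional law of $\xi$. Then:
\begin{itemize}
\item[(i)] $Z'_t=Y_t-\int_0^t\E_r\zeta\dd r$ is a standard Brownian motion independent of $\mathcal G_0$;
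\item[(ii)] $\E|\E_t\xi|^2=\E|\E_0\xi|^2+\int_0^t\E|\Cov_r(\xi,\zeta)|^2\dd r$;
\item[(iii)] $\E\Ent(\nu_t\mid\nu_0)\leq\frac t2\,\E|\zeta|^2$.
\end{itemize}
\end{lem}

\section{Lower estimates and entropy numbers}\label{sec:entropy}
The lower estimate in Theorem \ref{intr:main} is known. We recall the argument, because this estimate is also used in the proof of the upper one.

\begin{prop}[\cite{alm2}]\label{prop:lower}
If $A:H_I\to E$, $|I|\leq d$ and $p\geq1$, then $\Phi_p(A)\lesssim_d\|A(G_I)\|_{L^p}$.
\end{prop}
\begin{proof}
Let $k\in J\subset I$ and $M\in H_J$. Given $(G_j)_{j\neq k}$, the variable $\langle M,G_J\rangle$ is Gaussian with standard deviation $|M_{G_{J\setminus\{k\}}}|$. By \eqref{eq:kahane} and \eqref{eq:contr},
\[
\|\langle M,G_J\rangle\|_{L^p}\gtrsim\sqrt p\,\E|M_{G_{J\setminus\{k\}}}|\gtrsim_d\sqrt p\,|M|.
\]
Composing with functionals, we get $\sqrt p\,\|T\|\lesssim_d\|T(G_J)\|_{L^p}$ for every $T:H_J\to E$. Apply this with the variables outside $J$ fixed, and integrate. For $y$ in the unit ball of $H_J$ we obtain
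\[
\sqrt p\,\|A(y\otimes G_{I\setminus J})\|_{L^p}\lesssim_d\|A(G_I)\|_{L^p}.
\]
It remains to repeat this for each $J\in\cP$ and to bound the last $L^p$ norm from below by the $L^1$ norm.
\end{proof}

Let $T$ be an operator from a Euclidean space into $E$, and let $q\geq1$. We denote by $e_q(T)$ the infimum of all $r$ such that the image of the unit ball under $T$ can be covered by at most $4\e^q$ closed balls of radius $r$. This quantity is homogeneous and continuous in $T$.

For $|I|=1$, the following proposition is the dual Sudakov inequality \cite{ptj}. We adapt the proof by translation and packing from \cite[Section 3.3]{lt}. Related estimates for order two appear in \cite{talchaos}.

\begin{prop}\label{prop:sudakov}
If $T:H_I\to E$, $1\leq|I|\leq d$ and $q\geq1$, then
\begin{equation}
e_q(T)\lesssim_dq^{-1/2}\|T\|_\emptyset+\sum_{\emptyset\neq J\subsetneq I}\|T\|_{\{J\}}.
\end{equation}
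\end{prop}
\begin{proof}
Assume that $T\neq0$. Fix $k\in I$ and put $I'=I\setminus\{k\}$. For $M\in H_I$ with $|M|\leq1$, consider the function
\[
Q=T(G_{I'}\otimes M_{G_{I'}})
\]
of $(G_j)_{j\in I'}$. By \eqref{eq:contr}, its Hoeffding components are
\[
P_\emptyset Q=TM,\qquad P_VQ=(\id-\E)^{\otimes V}T(G_V\otimes M_{G_V})\quad\text{for }\emptyset\neq V\subset I'.
\]
Corollary \ref{cor:dec} and \eqref{eq:contr} give
\[
\E\|P_VQ\|\leq2^{|V|}\,\E\|T(G_V\otimes M_{G'_V})\|\leq2^{|V|}\|T\|_{\{I\setminus V\}}.
\]
Therefore
\begin{equation}\label{eq:planted}
\E\big\|T(G_I)+\sqrt q\,Q-\sqrt q\,TM\big\|\leq\Delta:=\|T\|_\emptyset+2^d\sqrt q\sum_{\emptyset\neq J\subsetneq I}\|T\|_{\{J\}}.
\end{equation}

Let $\mu$ be the law of $(G_j)_{j\in I}$. Let $\nu_M$ be the law of the same sequence with $G_k$ replaced by $G_k+\sqrt q\,M_{G_{I'}}$. Given the other variables this is a translation, so
\[
\Ent(\nu_M\mid\mu)=\frac q2\,\E|M_{G_{I'}}|^2\leq\frac q2.
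\]
The replacement turns $T(G_I)$ into $T(G_I)+\sqrt q\,Q$. By \eqref{eq:planted}, the set
\[
S_M=\Big\{(u_j)_{j\in I}:\ \Big\|T\Big(\bigotimes_{j\in I}u_j\Big)-\sqrt q\,TM\Big\|\leq2\Delta\Big\}
\]
satisfies $\nu_M(S_M)\geq\frac12$. Hence $\mu(S_M)\geq\frac14\e^{-q}$ by \eqref{eq:entset}.

If $\|TM-TM'\|>4\Delta/\sqrt q$, then $S_M$ and $S_{M'}$ are disjoint. So a family of points $TM$ with mutual distances greater than $4\Delta/\sqrt q$ has at most $4\e^q$ elements. Taking a maximal such family, we get $e_q(T)\leq4\Delta/\sqrt q$.
\end{proof}

\section{Norms of Gaussian operators}\label{sec:core}
Throughout this section, $K$ is a finite-dimensional Euclidean space, $A:H\otimes K\to E$ is linear and $G$ is a standard Gaussian vector in $H=\R^n$. Thus $A_G:K\to E$ is a Gaussian random operator. Put
\begin{equation}
\alpha=\sup_{|y|\leq1}\E\|A(G\otimes y)\|,\qquad
\beta=\|A\|,\qquad
\sigma=\sup_{|u|,|y|\leq1}\|A(u\otimes y)\|.
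\end{equation}

\begin{thm}\label{thm:core}
For every $q\geq1$,
\begin{equation}
\big(\E\|A_G\|^2\big)^{1/2}\lesssim\big(\E\,e_q(A_G)^2\big)^{1/2}+\alpha+\beta+\sqrt q\,\sigma .
\end{equation}
\end{thm}

Denote the left-hand side by $w$. We may assume that $w>0$ and that $E$ is finite-dimensional. (If $E$ is replaced by the range of $A$, the numbers $e_q(A_G)$ grow at most by a factor of $2$.) Choose a Borel function $\tau=\tau(G)$ with values in the unit ball of $E^*$ such that $|A_G^*\tau|=\|A_G\|$, and put
\begin{equation}
x=w^{-1}A_G^*\tau\in K.
\end{equation}
Then $\E|x|^2=1$. Also $|x|\leq\sigma|G|/w$, so $|x|$ has all exponential moments. For every square integrable random vector $y$ in $K$,
\begin{equation}\label{eq:test}
w\,\E\langle x,y\rangle=\E\,\tau\big(A(G\otimes y)\big)\leq\E\|A(G\otimes y)\|.
\end{equation}

\subsection{A double indexed filtration}
Let $B$ and $Z$ be standard Brownian motions in $H$ and $K$ respectively, with $G,B,Z$ independent. For $s,t\geq0$, define
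\begin{equation}
X_s=sG+B_s,\qquad Y_t=tx+Z_t,
\end{equation}
and let $\F_{s,t}$ be generated by $(X_r)_{r\leq s}$ and $(Y_r)_{r\leq t}$. We write $\E_{s,t}$ and $\Cov_{s,t}$ for conditioning on $\F_{s,t}$. Bayes' formula provides versions which are jointly measurable in $s,t$ and the sample point.

Lemma \ref{lem:filter} applies in each index when the other is fixed. In the index $s$ we take $\zeta=G$ and $\mathcal G_0=\F_{0,t}$. In the index $t$ we take $\zeta=x$ and $\mathcal G_0=\F_{s,0}$. We will estimate
\begin{equation}
\varphi(s,t)=\E|\E_{s,t}x|^2
\end{equation}
from above and from below. We use the notation
\begin{equation}
v_s=\frac1{1+s},\qquad\varepsilon_t=\frac{2\alpha+\beta+\sqrt t\,\sigma}w .
\end{equation}
Note that $X_s$ has the law of $\sqrt{s(1+s)}\,G$. Given $\F_{s,0}$, the vector $G$ is Gaussian with mean $v_sX_s$ and covariance $v_s\id$. The first lemma measures how much this changes when $Y$ is observed too.

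\begin{lem}\label{lem:coupling}
For all $s,t\geq0$ we can write
\begin{equation}\label{eq:coupling}
G=v_sX_s+\sqrt{v_s}\,W+U,
\end{equation}
where $W$ is a standard Gaussian vector independent of $\F_{s,t}$ and $\E|U|^2\leq t$. Moreover, the matrices $\Gamma_{s,t}=\Cov_{s,t}(G)-v_s\id$ satisfy
\begin{equation}\label{eq:gamma}
\int_0^1\E|\Gamma_{s,t}|^2\dd s\leq3t.
\end{equation}
\end{lem}
\begin{proof}
By Lemma \ref{lem:filter}(iii), the expected entropy of the law of $G$ given $\F_{s,t}$, relative to its law given $\F_{s,0}$, is at most $t/2$. Theorem \ref{thm:transport}, applied conditionally on $\F_{s,t}$, gives \eqref{eq:coupling} with $\E|U|^2\leq v_st\leq t$.

Fix $t$ and put $\chi(s)=\E|\E_{s,t}G-v_sX_s|^2$. By \eqref{eq:coupling}, $\chi(s)=\E|\E_{s,t}U|^2\leq t$. By orthogonality,
\begin{equation}\label{eq:trace}
\E\tr\Cov_{s,t}(G)=n-\E|\E_{s,t}G|^2=nv_s-\chi(s).
\end{equation}
Lemma \ref{lem:filter}(ii) in the index $s$, with $\xi=G$, therefore yields
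\[
\int_0^1\E|\Cov_{s,t}(G)|^2\dd s=\frac n2+\chi(1)-\chi(0).
\]
Expanding the square and using \eqref{eq:trace}, we also have
\[
\E|\Gamma_{s,t}|^2=\E|\Cov_{s,t}(G)|^2-nv_s^2+2v_s\chi(s).
\]
Since $\int_0^1v_s^2\dd s=\frac12$, the dimension cancels. The left-hand side of \eqref{eq:gamma} equals $\chi(1)-\chi(0)+2\int_0^1v_s\chi(s)\dd s\leq3t$.
\end{proof}

Next we bound the components of $x$ of orders zero and one with respect to $W$.

\begin{lem}\label{lem:loworder}
We have $\varphi(0,t)\leq\varepsilon_t^2$. If $W$ is as in \eqref{eq:coupling}, then
\begin{equation}\label{eq:linearpart}
\big(\E|\Cov_{s,t}(x,W)|^2\big)^{1/2}\leq\sqrt s+\varepsilon_t .
\end{equation}
\end{lem}
\begin{proof}
For $s=0$, \eqref{eq:coupling} reads $G=W+U$, and $W$ is independent of $y=\E_{0,t}x$. By \eqref{eq:test},
\[
w\,\varphi(0,t)\leq\E\|A(W\otimes y)\|+\E\|A(U\otimes y)\|\leq(\alpha+\sqrt t\,\sigma)\,\varphi(0,t)^{1/2}.
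\]
This proves the first claim.

For the second, let $D=\Cov_{s,t}(x,W)$, which is an $\F_{s,t}$-measurable operator from $H$ to $K$. Put $\kappa^2=\E|D|^2$. By Bessel's inequality, $\kappa\leq1$. The vector $y=DW$ satisfies $\E\langle x,y\rangle=\E|y|^2=\kappa^2$. So \eqref{eq:test} and \eqref{eq:coupling} give
\begin{equation}\label{eq:threeterms}
w\kappa^2\leq\E\|A(v_sX_s\otimes y)\|+\E\|A(W\otimes DW)\|+\E\|A(U\otimes y)\|.
\end{equation}
The vector $v_sX_s$ has the law of $\sqrt{sv_s}\,G$. By the Cauchy--Schwarz inequality, the first term is at most $\sqrt s\,w\kappa$ and the third is at most $\sqrt t\,\sigma\kappa$.

In the second term, condition on $\F_{s,t}$, so that $D$ is fixed. The mean of $W\otimes DW$ has Euclidean norm $|D|$. By Corollary \ref{cor:dec} with $|V|=1$, if $W'$ is a standard Gaussian vector independent of everything else, then
\[
\E_{s,t}\|A(W\otimes DW)\|\leq\beta|D|+2\,\E_{s,t}\|A(W\otimes DW')\|\leq(\beta+2\alpha)|D|.
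\]
Thus \eqref{eq:threeterms} implies $w\kappa^2\leq w\kappa(\sqrt s+\varepsilon_t)$.
\end{proof}

\subsection{Two estimates for the conditional mean}
Up to error terms, the next two lemmas say that $\varphi(s,t)\leq2s^2$ and $\varphi(s,t)\geq s/2$. For small $s$ these bounds are incompatible, so the error terms cannot all be small.

\begin{lem}\label{lem:upper}
Let $t_0,L>0$. There exists $t\in[t_0,\e^Lt_0]$ such that
\begin{equation}
\varphi(s,t)\leq2s^2+5\varepsilon_t^2+9L^{-1/2}\qquad\text{for all }s\in[0,1].
\end{equation}
\end{lem}
\begin{proof}
Put $a(s,t)=\E|\Cov_{s,t}(x)|^2$. By Lemma \ref{lem:filter}(ii) in the index $t$, we have $\int_0^\infty a(s,t)\dd t\leq\E|x|^2=1$ for each $s$. The integral of $1/(Lt)$ over $[t_0,\e^Lt_0]$ is $1$, so this interval contains a $t$ with
\begin{equation}\label{eq:goodt}
\int_0^1a(s,t)\dd s\leq\frac1{Lt}.
\end{equation}

Fix this $t$. For a given $s\in[0,1]$, take $W$ and $U$ from \eqref{eq:coupling} and let $\Sigma=\Cov_{s,t}(U)$. The vectors $U$ and $G-\sqrt{v_s}\,W$ differ by an $\F_{s,t}$-measurable vector. Hence, in the order of symmetric matrices,
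\[
0\leq\Sigma\leq2\Cov_{s,t}(G)+2v_s\id\leq2\Gamma_{s,t}+4\,\id .
\]
Multiplying by $\Sigma$ and taking the trace, we get
\[
|\Sigma|^2\leq2|\Sigma|\,|\Gamma_{s,t}|+4\tr\Sigma\leq\tfrac12|\Sigma|^2+2|\Gamma_{s,t}|^2+4\tr\Sigma .
\]
Since $\E\tr\Sigma\leq\E|U|^2\leq t$, it follows that $\E|\Sigma|^2\leq4\E|\Gamma_{s,t}|^2+8t$.

Now write
\[
\Cov_{s,t}(x,G)=\sqrt{v_s}\,\Cov_{s,t}(x,W)+\Cov_{s,t}(x,U).
\]
We use \eqref{eq:linearpart} for the first summand, and \eqref{eq:covcs} followed by the Cauchy--Schwarz inequality for the second. This gives
\begin{equation}\label{eq:derivative}
\E|\Cov_{s,t}(x,G)|^2\leq4s+4\varepsilon_t^2+2a(s,t)^{1/2}\big(4\E|\Gamma_{s,t}|^2+8t\big)^{1/2},
\end{equation}
an inequality in which the coupling no longer appears. By \eqref{eq:goodt} and \eqref{eq:gamma}, the integral of the last term over $s\in[0,1]$ is at most $2(20/L)^{1/2}\leq9L^{-1/2}$. Finally, by Lemma \ref{lem:filter}(ii) in the index $s$,
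\[
\varphi(s,t)=\varphi(0,t)+\int_0^s\E|\Cov_{r,t}(x,G)|^2\dd r .
\]
We conclude by inserting \eqref{eq:derivative} and the bound $\varphi(0,t)\leq\varepsilon_t^2$.
\end{proof}

\begin{lem}\label{lem:lower}
For $0<s\leq1$, $t>0$ and $q\geq1$,
\begin{equation}
\Big(\frac s2\Big)^{1/2}\leq\varphi(s,t)^{1/2}+\Big(\frac{24q}t\Big)^{1/2}+\frac2w\big(\E\,e_q(A_G)^2\big)^{1/2}.
\end{equation}
\end{lem}
\begin{proof}
Let $T=A_{X_s}$. The vector $B_s$ is centered and independent of $(\tau,x)$. Together with the equality in \eqref{eq:test}, this gives
\begin{equation}\label{eq:signal}
sw=\E\,\tau\big(A(X_s\otimes x)\big)\leq\E\|Tx\|.
\end{equation}
By Lemma \ref{lem:filter}(i) in the index $t$,
\begin{equation}\label{eq:innovation}
x=\bar x+\frac{Z_t'}t-\frac{Z_t}t,\qquad\bar x=\frac1t\int_0^t\E_{s,r}x\dd r .
\end{equation}
Each of $Z_t$ and $Z'_t$ is a centered Gaussian vector with covariance $t\cdot\id$, independent of $\F_{s,0}$. As $\varphi$ is nondecreasing in its second argument, $\E|\bar x|^2\leq\varphi(s,t)$.

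Condition on $\F_{s,0}$, so that $T$ is fixed, and let $\rho>e_q(T)$. Cover the image of the unit ball by balls of radius $\rho$ with centers $c_1,\ldots,c_N$, where $N\leq4\e^q\leq\e^{3q}$. Let $\tau_j$ be a norming functional for $c_j$ and let $a_j=T^*\tau_j$, so that $|a_j|\leq\|T\|$. If $\|Ty-c_j\|\leq\rho$, then $\|Ty\|\leq\tau_j(c_j)+\rho\leq\langle a_j,y\rangle+2\rho$. By homogeneity,
\[
\|Ty\|\leq\max_{j\leq N}\langle a_j,y\rangle+2\rho|y|\qquad\text{for all }y\in K.
\]
Take $y=x$, and split the maximum into three according to \eqref{eq:innovation}. Apply \eqref{eq:max} to the two Gaussian terms and let $\rho$ decrease to $e_q(T)$. We obtain
\[
\E_{s,0}\|Tx\|\leq\|T\|\Big(\E_{s,0}|\bar x|+2\sqrt{6q/t}\Big)+2e_q(T)\,\E_{s,0}|x|.
\]
The operator $T$ has the law of $\sqrt{s(1+s)}\,A_G$, and $s(1+s)\leq2s$. So the Cauchy--Schwarz inequality gives
\[
\E\|Tx\|\leq\sqrt{2s}\,\Big(w\,\varphi(s,t)^{1/2}+w\sqrt{24q/t}+2\big(\E\,e_q(A_G)^2\big)^{1/2}\Big).
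\]
It remains to compare this with \eqref{eq:signal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:core}]
Take $s=1/50$, $L=10^8$ and $t_0=10^5q$, and let $t$ be given by Lemma \ref{lem:upper}. Then
\[
\varphi(s,t)^{1/2}\leq\sqrt2\,s+\sqrt5\,\varepsilon_t+3L^{-1/4}\leq0.06+3\varepsilon_t,\qquad\Big(\frac{24q}t\Big)^{1/2}\leq0.02 .
\]
Since $(s/2)^{1/2}=0.1$, Lemma \ref{lem:lower} yields
\[
0.02\,w\leq3\big(2\alpha+\beta+\sqrt t\,\sigma\big)+2\big(\E\,e_q(A_G)^2\big)^{1/2}.
\]
As $t\leq\e^Lt_0\lesssim q$, the theorem follows.
\end{proof}

\section{Chaos of arbitrary order}\label{sec:chaos}
\subsection{Decoupled chaos}
Theorem \ref{thm:core} holds in every Banach space with the same constant. We can therefore absorb any of the Gaussian variables into the target space and iterate.

\begin{cor}\label{cor:block}
Let $1\leq|I|\leq d$, $k\notin I$, $A:H_{I\cup\{k\}}\to E$ and $q\geq1$. Then the random operator $A_{G_k}:H_I\to E$ satisfies
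\begin{equation}\label{eq:block}
\E\|A_{G_k}\|\lesssim_d\frac{\|A\|_\emptyset}{\sqrt q}+\sum_{\emptyset\neq J\subset I}\Big(\|A\|_{\{J\}}+\|A\|_{\{J\cup\{k\}\}}+\sqrt q\,\|A\|_{\{J,\{k\}\}}\Big).
\end{equation}
\end{cor}
\begin{proof}
Denote the right-hand side by $R$. For $\emptyset\neq J\subset I$, put $w_J=\big(\E\|A_{G_k}\|_{\{J\}}^2\big)^{1/2}$ and define
\[
\tilde A:H_{\{k\}}\otimes H_J\to L^1(E),\qquad\tilde Az=A(z\otimes G_{I\setminus J}).
\]
Here $L^1(E)$ is the Bochner space of functions of $(G_j)_{j\in I\setminus J}$. By Fubini's theorem, $\|\tilde A_u\|_\cP=\|A_u\|_\cP$ for $u\in H_{\{k\}}$ and $\cP\in\Pi(J)$. The parameters of Section \ref{sec:core} for $\tilde A$, with $K=H_J$, are
\[
w=w_J,\qquad\alpha=\|A\|_{\{J\}},\qquad\beta=\|A\|_{\{J\cup\{k\}\}},\qquad\sigma=\|A\|_{\{J,\{k\}\}}.
\]
By Proposition \ref{prop:sudakov},
\[
e_q(\tilde A_u)\lesssim_dq^{-1/2}\|A_u\|_\emptyset+\sum_{\emptyset\neq J'\subsetneq J}\|A_u\|_{\{J'\}}.
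\]
Moreover, $\big(\E\|A_{G_k}\|_\emptyset^2\big)^{1/2}\lesssim\|A\|_\emptyset$ by \eqref{eq:conc}. So Theorem \ref{thm:core} gives
\[
w_J\lesssim_dR+\sum_{\emptyset\neq J'\subsetneq J}w_{J'}.
\]
By induction on $|J|$, we have $w_J\lesssim_dR$ for all $J$. The case $J=I$ implies \eqref{eq:block}.
\end{proof}

\begin{thm}\label{thm:main}
For every Banach space $E$, every linear $A:H_{[d]}\to E$ and every $1\leq p<\infty$,
\begin{equation}
\|A(G_{[d]})\|_{L^p}\simeq_d\Phi_p(A).
\end{equation}
\end{thm}
\begin{proof}
In view of Proposition \ref{prop:lower}, only the upper estimate is needed. We use induction on $d$, the case $d=0$ being trivial. Let $d\geq1$, assume the estimate for all smaller orders, and put $S=A(G_{[d]})$.

Let $\mathcal Q\in\Pi([d])$ be nonempty and let $y=\bigotimes_{J\in\mathcal Q}y_J$ with $|y_J|\leq1$. The induction hypothesis for $A_y$ and repeated use of \eqref{eq:phimono} give
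\begin{equation}\label{eq:lowerorder}
p^{|\mathcal Q|/2}\big\|A\big(y\otimes G_{[d]\setminus\bigcup\mathcal Q}\big)\big\|_{L^p}\lesssim_dp^{|\mathcal Q|/2}\Phi_p(A_y)\leq\Phi_p(A).
\end{equation}

Applying the induction hypothesis with $G_d$ fixed, we also get
\[
\|S\|_{L^p}\lesssim_d\sum_{\cP\in\Pi([d-1])}p^{|\cP|/2}\big\|\,\|A_{G_d}\|_\cP\big\|_{L^p}.
\]
The function $u\mapsto\|A_u\|_\cP$ is a seminorm on $H_{\{d\}}$, and its supremum on the unit ball is $\|A\|_{\cP\cup\{\{d\}\}}$. Furthermore, $\E\|A_{G_d}\|_\emptyset=\|A\|_\emptyset$. Hence, by \eqref{eq:conc},
\begin{equation}\label{eq:reduction}
\|S\|_{L^p}\lesssim_d\Phi_p(A)+\sum_{\emptyset\neq\cP\in\Pi([d-1])}p^{|\cP|/2}\,\E\|A_{G_d}\|_\cP .
\end{equation}

Fix a nonempty $\cP\in\Pi([d-1])$ and one of its elements $I$. Define
\[
\tilde A:H_{I\cup\{d\}}\to L^p(E),\qquad\tilde Az=A(z\otimes G_{[d-1]\setminus I}).
\]
For $u\in H_{\{d\}}$ and $y\in H_I$, apply Proposition \ref{prop:lower} to $A_{u\otimes y}$ and the family $\cP\setminus\{I\}$. Taking the supremum over $|y|\leq1$, we get
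\begin{equation}\label{eq:oneblock}
p^{|\cP|/2}\|A_u\|_\cP\lesssim_d\sqrt p\,\|\tilde A_u\|.
\end{equation}
By Jensen's inequality, $\|\tilde A\|_\emptyset\leq\|S\|_{L^p}$. By Jensen's inequality and \eqref{eq:lowerorder},
\[
p^{|\mathcal Q|/2}\|\tilde A\|_{\mathcal Q}\lesssim_d\Phi_p(A)\qquad\text{for }\emptyset\neq\mathcal Q\in\Pi(I\cup\{d\}).
\]
Thus Corollary \ref{cor:block}, applied to $\tilde A$ with $q=\lambda^2p$ and $\lambda\geq1$, gives
\[
\sqrt p\,\E\|\tilde A_{G_d}\|\lesssim_d\lambda^{-1}\|S\|_{L^p}+\lambda\,\Phi_p(A).
\]
Combining this with \eqref{eq:oneblock} and \eqref{eq:reduction}, we arrive at
\[
\|S\|_{L^p}\leq C_d\big(\lambda^{-1}\|S\|_{L^p}+\lambda\,\Phi_p(A)\big),
\]
where $C_d\geq1$ depends only on $d$. Since $\|S\|_{L^p}$ is finite, the choice $\lambda=2C_d$ completes the induction.
\end{proof}

The cardinality of $\Pi([d])$ depends only on $d$, so this proves Theorem \ref{intr:main}.

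\subsection{Polynomials and tails}
\begin{thm}\label{thm:poly}
The equivalence \eqref{eq:poly} holds for every polynomial $f:H\to E$ of degree at most $d$ and every $1\leq p<\infty$.
\end{thm}
\begin{proof}
We may assume that $\E f(G)=0$. In the notation of \eqref{eq:hermite}, the identity \eqref{eq:split1} and Jensen's inequality give
\begin{equation}\label{eq:componentbound}
\|f_m(G)\|_{L^p}\leq\frac{m^{m/2}}{m!}\|A_m(G_{[m]})\|_{L^p}.
\end{equation}
The identity \eqref{eq:split2}, applied to $f_1+\ldots+f_m$, gives
\[
\|A_m(G_{[m]})\|_{L^p}\leq2^mm^{m/2}\Big\|f(G)-\sum_{j>m}f_j(G)\Big\|_{L^p}.
\]
Using these two inequalities alternately for $m=d,d-1,\ldots,1$, we see that $\|A_m(G_{[m]})\|_{L^p}\lesssim_d\|f(G)\|_{L^p}$ for each $m$. Summing \eqref{eq:componentbound} gives the reverse bound, so
\begin{equation}\label{eq:polydec}
\|f(G)\|_{L^p}\simeq_d\sum_{m=1}^d\|A_m(G_{[m]})\|_{L^p}.
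\end{equation}
Now apply Theorem \ref{thm:main} to each summand. By \eqref{eq:polydec} with $p=1$, the sum of the terms with $\cP=\emptyset$ is equivalent to $\E\|f(G)\|$.
\end{proof}

\begin{cor}\label{cor:tails}
Let $f:H\to E$ be a nonconstant polynomial of degree at most $d$. Put $R=\|f(G)-\E f(G)\|$ and
\begin{equation}
\eta(u)=\min_{1\leq m\leq d}\ \min_{\emptyset\neq\cP\in\Pi([m])}\Big(\frac u{\|A_m\|_\cP}\Big)^{2/|\cP|},
\end{equation}
with the convention $u/0=\infty$. There is a constant $C$ depending only on $d$ such that, for all $u>0$,
\begin{align}
\Prob(R\geq C\,\E R+u)&\leq C\e^{-\eta(u)/C},\\
\Prob(R\geq C^{-1}\E R+u)&\geq C^{-1}\e^{-C\eta(u)}.
\end{align}
\end{cor}
\begin{proof}
For $p>0$, let $h(p)$ be the maximum of $p^{|\cP|/2}\|A_m\|_\cP$ over the same $m$ and $\cP$. Then $h(\eta(u))=u$, and $\lambda^{1/2}h(p)\leq h(\lambda p)\leq\lambda^{d/2}h(p)$ for $\lambda\geq1$. By Theorem \ref{thm:poly}, there is $C_0\geq1$ depending only on $d$ such that
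\[
C_0^{-1}\big(\E R+h(p)\big)\leq\|R\|_{L^p}\leq C_0\big(\E R+h(p)\big)\qquad\text{for }p\geq1.
\]
Take $p=\eta(u)/(\e C_0)^2$. If $p\geq1$, Chebyshev's inequality gives $\Prob(R\geq\e C_0\E R+u)\leq\e^{-p}$. If $p<1$, this probability is trivially at most $\e^{1-p}$.

For the lower bound, take $p=\max(1,4C_0^2\eta(u))$. Then $\frac12\|R\|_{L^p}\geq\E R/(2C_0)+u$. By the Paley--Zygmund inequality for $R^p$,
\[
\Prob\big(R\geq\tfrac12\|R\|_{L^p}\big)\geq\frac14\Big(\frac{\|R\|_{L^p}}{\|R\|_{L^{2p}}}\Big)^{2p}\geq\frac14\big(2^{d/2}C_0^2\big)^{-2p}.\qedhere
\]
\end{proof}

If $g_1,\ldots,g_4$ are independent standard Gaussian variables, then $g_1g_2+g_3g_4$ has the symmetric exponential law. After this substitution, Theorem \ref{thm:poly} and Corollary \ref{cor:tails} also give two-sided estimates for polynomials in independent exponential variables with values in any Banach space.

\section{Appendix}\label{sec:app}
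\begin{proof}[Proof of Lemma \ref{lem:filter}]
The integrability assumptions hold almost surely for the conditional law of $(\xi,\zeta)$ given $\mathcal G_0$. So we may condition on $\mathcal G_0$ and assume that it is trivial. Let $\mu$ be the law of $(\xi,\zeta)$. By the Cameron--Martin and Bayes formulas, the law of $(\xi,\zeta)$ given $\mathcal G_t$ has density $\rho_{t,Y_t}$ with respect to $\mu$, where
\[
\rho_{t,y}(a,z)=\frac{\exp\big(\langle z,y\rangle-t|z|^2/2\big)}{\int\exp\big(\langle z',y\rangle-t|z'|^2/2\big)\dd\mu(a',z')}.
\]

The process $Z'$ is continuous and adapted to $(\mathcal G_t)$, and it has the same quadratic covariations as $Z$. For $r<t$,
\[
\E_r(Z'_t-Z'_r)=\E_r(Z_t-Z_r)+\int_r^t\E_r(\zeta-\E_u\zeta)\dd u=0.
\]
Hence (i) follows from Lévy's characterization of Brownian motion.

We have $\E_t\xi=h(t,Y_t)$, where $h(t,y)=\int a\,\rho_{t,y}(a,z)\dd\mu(a,z)$. By the integrability assumptions, $h$ is smooth for $t\geq0$. Differentiating under the integral sign gives $\nabla_yh(t,Y_t)=\Cov_t(\xi,\zeta)$. By Itô's formula and (i), the process
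\[
\E_t\xi-\E_0\xi-\int_0^t\Cov_r(\xi,\zeta)\dd Z'_r
\]
has finite variation. It is also a continuous local martingale starting at $0$, so it vanishes. The martingale $\E_t\xi$ is square integrable, and taking the expectation of its quadratic variation gives (ii).

Finally, relative entropy does not increase on passing to a marginal. So $\E\Ent(\nu_t\mid\nu_0)$ is at most $\E\log\rho_{t,Y_t}(\xi,\zeta)$, which is the mutual information of $(\xi,\zeta)$ and $Y_t$. For $t>0$, let $\gamma_b$ be the Gaussian measure with mean $b$ and covariance $t\cdot\id$, and let $\pi$ be the law of $Y_t$. This mutual information equals
\[
\E\Ent(\gamma_{t\zeta}\mid\pi)=\E\Ent(\gamma_{t\zeta}\mid\gamma_0)-\Ent(\pi\mid\gamma_0)\leq\frac t2\,\E|\zeta|^2,
\]
which proves (iii).
\end{proof}

\end{document}
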